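\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,times}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem*{Corollaryx}{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\PM}{\mathscr{P}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\Fbar}{\overline{\FF}_p}
\DeclareMathOperator{\Pic}{Pic}
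\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Genus-One Fibrations]{Arithmetic Moduli and Lifting of Genus-One Fibrations with Multiple Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J27, 14J10, 14G17}

\begin{abstract}
We study the lifting problem for surfaces with $H^1(\OO_X)=0$ that are not of general type.
Such a surface lifts to characteristic zero unless it is quasi-elliptic with more than
$3\chi(\OO_X)+3$ multiple fibers in characteristic $2$, or with more than $5\chi(\OO_X)+3$ in characteristic $3$.
Both bounds are sharp for every value of $\chi(\OO_X)$.
In particular, there are surfaces with $H^1(\OO_X)=H^2(\OO_X)=0$ that do not even lift formally.
These results come from the moduli space over the integers of genus-one fibrations with given multiple fibers,
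for which we decide exactly when it is flat.
\end{abstract}

\maketitle

\section*{Introduction}

Bombieri and Mumford \cite{BM2}, \cite{BM3} extended the Enriques classification to positive characteristic.
It is natural to ask which surfaces in their classification are reductions of surfaces in characteristic zero.
Suppose that $X$ is a minimal surface with $H^1(\OO_X)=0$ that is not of general type.
Then $X$ is rational, a K3 surface, a classical Enriques surface, or it has Kodaira dimension one
and carries a genus-one fibration over $\PP^1$.

Rational surfaces obviously lift, and K3 surfaces lift by a theorem of Deligne \cite{Deligne}.
For Enriques surfaces, lifting is due to Lang \cite{Lang} in odd characteristic and to
Liedtke \cite{Liedtke} in general.
Liedtke's proof describes a moduli space over $\ZZ$ by means of explicit equations for the canonical double cover.

Surfaces of Kodaira dimension one form infinitely many families.
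If the fibration has a section, one can lift a Weierstra\ss\ equation, and we refer to
Seiler \cite{Seiler} for the resulting moduli spaces.
Without a section, no such equation is available.
Moreover, when the characteristic $p$ divides the degree of all multisections, fibrations with the same Jacobian and the
same multiple fibers can move in continuous families.
Katsura and Ueno \cite{KU} raised the lifting question for elliptic surfaces, and
Partsch \cite{Partsch} found elliptic fiber bundles in characteristics $2$ and $3$ that do not lift.
His examples have $H^1(\OO_X)\neq0$, and so do the quasi-elliptic counterexamples of Raynaud \cite{Raynaud}
to Kodaira vanishing.
\medskip

In this article, we treat surfaces with $H^1(\OO_X)=0$.
The arguments apply in every characteristic, but our main interest is in $p=2$ and $p=3$,
where the answer depends on the number of multiple fibers.
We say that $X$ \emph{lifts} if it is, possibly after an extension of the ground field, the special fiber of a smooth and projective
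scheme over a discrete valuation ring of characteristic zero.

\begin{Theoremx}
Let $X$ be a smooth projective surface over an algebraically closed field $k$ of characteristic $p>0$.
Assume that $H^1(\OO_X)=0$ and that $X$ is not of general type.
Then $X$ lifts over a finite extension of $W(k)$, except possibly if its minimal model is
quasi-elliptic with $r$ multiple fibers and
$$
 p=2,\quad r>3\chi(\OO_X)+3 \qquad\mbox{or}\qquad p=3,\quad r>5\chi(\OO_X)+3 .
$$
\end{Theoremx}

Multiple fibers of a quasi-elliptic fibration produce torsion in the Picard group, which gives a
criterion that does not mention a fibration.

\begin{Corollaryx}
If $X$ is not of general type and $\Pic^\tau(X)$ is \'etale of order less than $64$, then $X$ lifts.
\end{Corollaryx}

None of the exceptional cases can be removed.

\begin{Theoremx}
Let $\chi\geq1$. Assume that $p=2$ and $r>3\chi+3$, or that $p=3$ and $r>5\chi+3$.
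Then there is a quasi-elliptic surface in characteristic $p$ with $H^1(\OO_X)=0$, with $\chi(\OO_X)=\chi$, and with $r$ multiple fibers,
which does not lift.
For $\chi=1$, there is such a surface over $\Fbar$ that has no formal lifting to characteristic zero.
\end{Theoremx}

For example, consider genus-one fibrations in characteristic $2$ with $H^1(\OO_X)=H^2(\OO_X)=0$
whose multiple fibers are $r$ double fibers.
For $r=2$ these are the classical Enriques surfaces.
For $r\leq6$ all of them lift, and for every $r\geq7$ some do not.

Both theorems are statements about the stack $\MM(\chi;\bm)$ of polarized genus-one fibrations $X\to\PP^1$
with $H^1(\OO_X)=0$, with $\chi(\OO_X)=\chi$, and with multiple fibers of multiplicities $\bm=(m_1,\dots,m_r)$.
We do not divide by the automorphisms of $\PP^1$.

\begin{Theoremx}
The stack $\MM(\chi;\bm)$ is algebraic and locally of finite type over $\ZZ$.
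\begin{enumerate}
\item Along the locus of elliptic fibrations, it is a flat local complete intersection over $\ZZ$
 of relative dimension $10\chi+1+r$.
\item The quasi-elliptic locus in characteristic $p$ is non-empty if and only if $p\leq3$ and all $m_i$ are equal to $p$.
 Its dimension is then $7\chi-2+2r$ if $p=2$, and $5\chi-2+2r$ if $p=3$.
\item If this dimension is at most $10\chi+1+r$, then the assertion in (1) holds along this locus, too.
 Otherwise, $\MM(\chi;\bm)$ has a component that lies in characteristic $p$.
\end{enumerate}
\end{Theoremx}

We follow Deligne \cite{Deligne} in deducing flatness from a comparison of dimensions.
The usual obstruction theory of $X$ does not see the $r$ moduli that come from the positions of the multiple fibers.
We recover them by deforming a morphism from $X$ to a root stack.
In order to bound the dimension in characteristic $p$ from above, we count torsors under the Jacobian over finite fields.
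They can vary continuously for two reasons.
The first is a unipotent part in the Brauer group, as Artin \cite{ArtinK3} observed for supersingular K3 surfaces.
The second is a multiple fiber over a point where the Jacobian has additive reduction.
For elliptic fibrations, each parameter gained in this way is paid for by a condition on the Jacobian or on the position of a multiple fiber.
For quasi-elliptic fibrations, the reduction is additive everywhere.
Hence every multiple fiber contributes two moduli rather than one, which explains the bounds.

We do not treat wild fibers, which are excluded by $H^1(\OO_X)=0$.
In particular, our results do not contain those of \cite{Liedtke} on non-classical Enriques surfaces.
Nor do we bound the ramification of the liftings.
\medskip

The article is organized as follows.

Section \ref{sec:gen} collects facts about genus-one fibrations and their Jacobians.

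In Section \ref{sec:def}, we construct the moduli stack and bound the number of its local equations.

In Section \ref{sec:count}, we count torsors and deduce upper bounds for the dimensions of the
elliptic and of the quasi-elliptic locus.

In Section \ref{sec:qe}, we construct enough quasi-elliptic fibrations to see that the second bound is attained.

Finally, Section \ref{sec:lift} contains the applications to flatness and lifting.

\section{Generalities on Genus-One Fibrations}
\label{sec:gen}

For the facts recalled in this section, we refer to \cite{BM2}, \cite{BM3} and \cite[Chapter V]{CD}.

Let $X$ be a smooth projective surface over an algebraically closed field $k$.
A \emph{genus-one fibration} is a morphism $f:X\to\PP^1$ with $f_*\OO_X=\OO_{\PP^1}$ whose fibers have arithmetic genus one and
contain no $(-1)$-curves.
It is determined by its generic fiber $X_\eta$, which is a regular and geometrically integral curve.
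The fibration is \emph{elliptic} if $X_\eta$ is smooth, and \emph{quasi-elliptic} otherwise.
In the latter case $p\in\{2,3\}$, and $X_\eta$ has exactly one non-smooth point, which has degree $p$.
Therefore, all multiple fibers then have multiplicity $p$.

\begin{Definition}
Let $\chi\geq1$ and let $\bm=(m_1,\dots,m_r)$ with $r\geq0$ and $m_i\geq2$.
A genus-one fibration is \emph{of type} $(\chi;\bm)$ if $H^1(\OO_X)=0$, if $\chi(\OO_X)=\chi$,
and if it has exactly $r$ multiple fibers $m_1F_1,\dots,m_rF_r$, of multiplicities $m_1,\dots,m_r$.
We denote by $t_i\in\PP^1$ the point under $F_i$.
\end{Definition}

Over other fields, the type refers to the base change to an algebraic closure.
We have $H^1(\OO_X)=0$ if and only if $R^1f_*\OO_X$ is torsion-free and $\chi(\OO_X)>0$.
For a fibration of type $(\chi;\bm)$, we have $R^1f_*\OO_X\cong\OO(-\chi)$ and
\begin{equation}\label{eq:can}
 \omega_X\;\cong\;f^*\OO(\chi-2)\otimes\OO_X\Big(\sum_i(m_i-1)F_i\Big).
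\end{equation}
In particular, $c_1^2=0$ and $c_2=12\chi$.

\subsection{Jacobians}
The smooth locus of $X_\eta$ is a torsor under $G:=\Pic^0_{X_\eta}$.
The \emph{Jacobian fibration} $J\to\PP^1$ is the genus-one fibration with a section that corresponds to the trivial torsor.
Its smooth locus is the N\'eron model of $G$, see \cite[Theorem 1.1]{LT} for a proof that includes the quasi-elliptic case.
We denote the identity component of the N\'eron model by $\cG$, and its group of components at a point $v$ by $\Phi_v$.

Put $\chi_0:=\chi(\OO_J)$.
Then $\Lie\cG\cong\OO(-\chi_0)$, and $\cG$ is the smooth locus of a minimal Weierstra\ss\ equation
with coefficients $a_j\in H^0(\PP^1,\OO(j\chi_0))$.
In the quasi-elliptic case we have $\chi_0\geq1$, since an equation with constant coefficients does not define a regular curve.
We use the following shapes of equations.
Here, $A$ is the affine space of coefficients, and $H$ is the group of coordinate changes over $\PP^1$ that preserve the shape.
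$$
\begin{array}{l|l|c|c}
 & \mbox{coefficients} & \dim A & \dim H\\ \hline
 \mbox{elliptic} & a_1,a_2,a_3,a_4,a_6 & 16\chi_0+5 & 6\chi_0+4\\
 \mbox{quasi-elliptic, }p=2 & a_4,a_6 & 10\chi_0+2 & 4\chi_0+3\\
 \mbox{quasi-elliptic, }p=3 & a_6 & 6\chi_0+1 & 2\chi_0+2
\end{array}
$$
Besides rescalings, $H$ consists of the substitutions $(x,y)\mapsto(x+\rho,\,y+\sigma x+\tau)$, where $\rho,\sigma,\tau$ have degrees
$2\chi_0,\chi_0,3\chi_0$.
In the second row we require $\rho=\sigma^2$, and in the third row $\sigma=\tau=0$.
The stabilizer in $H(k)$ of the equation of a genus-one fibration is finite.

In the quasi-elliptic case, $\cG$ can be defined by additive polynomials, as in Queen's work \cite{Queen}.
If $p=3$, we put $(u,v):=(1/y,\,x/y)$ and
\begin{gather*}
 \cV:=\OO(-3\chi_0)\oplus\OO(-\chi_0),\qquad \cW:=\OO(-3\chi_0),\\
 P(u,v):=v^3+a_6u^3-u .
\end{gather*}
If $p=2$, we put $(u,v,w):=(1,x,y)/(x^2+a_4)$ and
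\begin{gather*}
 \cW:=\OO(-4\chi_0)\oplus\OO(-2\chi_0),\qquad \cV:=\cW\oplus\OO(-\chi_0),\\
 P(u,v,w):=(u+v^2+a_4u^2,\;v+w^2+a_6u^2).
\end{gather*}
The substitutions above act linearly on $\cV$ and $\cW$, compatibly with $P$.
On each geometric fiber they reduce the equation to $y^2=x^3$.
In terms of the additive parameter $z=x/y$, we then have $(u,v)=(z^3,z)$ and $(u,v,w)=(z^4,z^2,z)$, respectively.
This gives an exact sequence of smooth group schemes over $\PP^1$
\begin{equation}\label{eq:add}
 0\,\to\,\cG\,\to\,\cV\,\stackrel{P}{\longrightarrow}\,\cW\,\to\,0 .
\end{equation}

\begin{Lemma}\label{lem:h1}
Let $J$ be quasi-elliptic, defined over a perfect field.
Then $P:H^1(\cV)\to H^1(\cW)$ is a smooth surjection of vector groups.
Its kernel has dimension $\chi_0-1$, and $H^1(\PP^1,\cG)$ is the group of rational points of this kernel.
\end{Lemma}

\begin{proof}
Up to sign, the linear part of $P$ is the projection $\cV\to\cW$.
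It is split and has kernel $\OO(-\chi_0)$, which proves the first two assertions.
The last one follows from (\ref{eq:add}) and $H^0(\cW)=0$.
\end{proof}

\subsection{Comparing a fibration with its Jacobian}
Let $f$ be of type $(\chi;\bm)$.
Since $f$ is cohomologically flat, $\Pic^0_{X/\PP^1}$ is a smooth algebraic space \cite[Theorem 7.3]{ArtinAlg},
with Lie algebra $R^1f_*\OO_X$.
By the N\'eron mapping property, the identity of $G$ extends to
\begin{equation}\label{eq:q}
 \Pic^0_{X/\PP^1}\,\longrightarrow\,\cG .
\end{equation}
On Lie algebras, this is a non-zero map $\OO(-\chi)\to\OO(-\chi_0)$.
Let $d_i\geq0$ be its order of vanishing at $t_i$. Then
\begin{equation}\label{eq:d}
 \sum_i d_i\;\leq\;\chi-\chi_0 .
\end{equation}
If $f$ is elliptic, then the kernel and the cokernel of this map of Lie algebras have the same length at every point
\cite[Theorem 3.1]{LLR}.
Thus, $\chi_0=\chi$ and $d_i=0$ in this case.
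For quasi-elliptic fibrations, (\ref{eq:d}) is all that we will need.

In both cases $\chi_0\geq1$, so that $\Pic(J)$ and the Mordell--Weil group $G(k(t))$ are finitely generated.

\begin{Lemma}\label{lem:pol}
Let $f:X\to\PP^1$ be of type $(\chi;\bm)$.
\begin{enumerate}
\item For every ample class $\lambda\in\Pic(X)$, only finitely many automorphisms of $X$ over $\PP^1$ preserve $\lambda$.
\item Up to such automorphisms, the number of ample classes with given self-intersection and given degree $n$ on the fibers
 is bounded in terms of $J$, $\chi$, $\bm$ and $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The automorphisms in (1) are the points of a group scheme of finite type.
On the other hand, they form a subgroup of $\Aut(X_\eta)$, which contains the Mordell--Weil group with finite index.
This group is countable even if $k$ is uncountable, and (1) follows.

The restriction of $\lambda$ to $X_\eta$ lies in a torsor under the Mordell--Weil group,
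on which the translation by $Q$ acts as $\pm nQ$.
Up to translations, there are thus at most $|G(k(t))/n|$ restrictions.
Two classes with the same restriction differ by a vertical divisor.
The degree of $\lambda$ on a component of a reducible fiber lies between $1$ and $n$, and there are at most
$2b_2(X)=24\chi-4$ such components.
If two classes have the same restriction and the same degrees, then their difference is an integral combination of a fiber and the $F_i$,
by Zariski's lemma.
If also their self-intersections agree, then this difference is numerically trivial.
This leaves at most $\prod m_i$ possibilities.
\end{proof}

\section{Moduli and Deformations}
\label{sec:def}

We fix a type $(\chi;\bm)$ and put
$$
 \delta\;:=\;10\chi+1+r .
$$

\begin{Definition}
An $S$-valued point of $\MM=\MM(\chi;\bm)$ consists of
\begin{enumerate}
\item a smooth and proper family of surfaces $X\to S$ and a morphism $f:X\to\PP^1_S$,
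\item disjoint sections $t_1,\dots,t_r$ of $\PP^1_S$, and relative effective Cartier divisors $F_i$ with $m_iF_i=f^{-1}(t_i)$,
\item a section $\lambda$ of $\Pic_{X/S}$,
\end{enumerate}
such that every geometric fiber is a genus-one fibration of type $(\chi;\bm)$ on which $\lambda$ is ample.
\end{Definition}

\begin{Proposition}\label{prop:stack}
$\MM$ is an Artin stack, locally of finite type over $\ZZ$, whose geometric points have finite automorphism groups.
The elliptic fibrations form an open substack.
\end{Proposition}

\begin{proof}
Polarized smooth surfaces form an Artin stack, locally of finite type over $\ZZ$.
The data $f$, $t_i$ and $F_i$ are relatively representable by the theory of Hilbert schemes.
We have to check that being of type $(\chi;\bm)$ is an open condition on these data.

The conditions that $H^1(\OO_X)=0$, that $\chi(\OO_X)=\chi$, that $f$ is surjective with $h^0(f^*\OO(1))=2$,
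and that (\ref{eq:can}) holds up to numerical equivalence, are open and necessary.
Assume that they hold.
The base of the Stein factorization of $f$ is rational, and it has degree one over $\PP^1$.
Since $\omega_X$ has degree zero on all vertical curves, $f$ is a genus-one fibration.
Its multiplicities $m_j'$ satisfy $\sum(1-1/m_j')=\sum(1-1/m_i)$ by the canonical bundle formula,
and the multiplicity at $t_i$ is divisible by $m_i$.
Thus, $f$ is of type $(\chi;\bm)$.

Automorphism groups are finite by Lemma \ref{lem:pol}, and the existence of a smooth fiber of $f$ is an open condition.
\end{proof}

\begin{Proposition}\label{prop:lower}
Let $k$ be algebraically closed of characteristic $p>0$, and let $x\in\MM(k)$.
Then $\dim_x(\MM\otimes k)\geq\delta$.
If equality holds, then $\MM$ is a flat local complete intersection over $\ZZ$ at $x$,
and $x$ lifts over a finite extension of $W(k)$.
\end{Proposition}

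\begin{proof}
Let $\Lambda=W(k)[[\tau_1,\dots,\tau_r]]$ be the universal deformation ring of the points $t_i$.
Let $\cC\to\PP^1_\Lambda$ be the stack of $m_i$-th roots of these points \cite{Cadman}.
Thus, if $\Theta:=[\mathbb{A}^1/\GG_m]$, then $\cC$ is the pull-back of the flat morphism $\Theta^r\to\Theta^r$ given by the $m_i$-th powers.
It is a smooth Artin stack over $\Lambda$, also if $p$ divides some $m_i$.
Giving $f$ and the $F_i$ is the same as giving a flat morphism $g:X\to\cC_k$, and similarly in families.

Disregarding $\lambda$ for the moment, we thus have to deform $g$ over Artin $\Lambda$-algebras, with fixed target $\cC$.
By \cite[Theorem 1.4]{Olsson}, the infinitesimal automorphisms, the tangent space and the obstructions are given by
$$
 T^j\,:=\,\Ext^j(L_{X/\cC_k},\OO_X),\qquad j=0,1,2 .
$$
Since $X$ and $\cC_k$ are smooth, $L_{X/\cC_k}$ is perfect of amplitude $[-1,0]$.
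Its cohomology sheaf in degree $-1$ is torsion-free and vanishes where $f$ is smooth, so it is zero.
By Serre duality, $T^3$ is dual to $H^{-1}(X,L_{X/\cC_k}\otimes\omega_X)=0$.
Hence $T^j=0$ for $j\notin\{0,1,2\}$.

The description of $\cC$ as a fiber product shows that, in the Grothendieck group,
$$
 [L_{X/\cC_k}]\,=\,[\Omega^1_X]-[f^*\Omega^1_{\PP^1}]-\sum_i\big([\OO_X(-F_i)]-[\OO_X(-m_iF_i)]\big).
$$
An invertible sheaf that is numerically proportional to a fiber has Euler characteristic $\chi$.
The tangent sheaf has Euler characteristic $(7c_1^2-5c_2)/6=-10\chi$.
Writing $n_j:=\dim T^j$, we obtain
$$
 n_0-n_1+n_2\,=\,-11\chi .
$$

The hull $R_0$ of this deformation problem is a quotient of a power series ring over $\Lambda$ in $n_1$ variables by $n_2$ elements.
Since $H^1(\OO_X)=0$, the locus to which $\lambda$ extends is defined by an ideal $I\subseteq R_0$.
The obstruction to extending $\lambda$ over $R_0/\mathfrak{m}I$ lies in $H^2(\OO_X)\otimes I/\mathfrak{m}I$.
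As in \cite{Deligne}, it follows that $I$ is generated by $h^2(\OO_X)=\chi-1$ elements.
Therefore,
$$
 R\,:=\,R_0/I\,\cong\,W(k)[[x_1,\dots,x_N]]/(g_1,\dots,g_c),
$$
where
$$
 N-c\,=\,r+n_1-n_2-(\chi-1)\,=\,n_0+\delta .
$$
The formal spectrum of $R$ is formally smooth of relative dimension $n_0$ over $\MM\otimes W(k)$, and so
$$
 \dim_x(\MM\otimes k)\,=\,\dim(R/p)-n_0\,\geq\,\delta .
$$
If equality holds, then $g_1,\dots,g_c,p$ is a regular sequence, and $R$ is a flat complete intersection over $W(k)$.
In this case, $R$ maps to a finite extension of $W(k)$.
The resulting formal family is polarized and thus algebraizable.
\end{proof}

\section{Counting Torsors}
\label{sec:count}

In this section, we bound the dimension of $\MM\otimes\Fbar$ from above.

\subsection{Local classes}
Let $K$ be a local field of characteristic $p$, and let $G$ be the Jacobian of an elliptic or quasi-elliptic curve over $K$.
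For $c\in H^1(K,G)$, let $C$ be the regular compactification of the corresponding torsor.
We denote by
$$
 \psi_c\,:\,G(K)\,=\,\Pic^0_C(K)\,\longrightarrow\,\Br(K)\,=\,\QQ/\ZZ
$$
the obstruction to representing a point of the Picard scheme by an invertible sheaf on $C$.

\begin{Lemma}\label{lem:duality}
Every fiber of the map $c\mapsto\psi_c$ has at most $p$ elements.
\end{Lemma}

\begin{proof}
If $G$ is an elliptic curve, then $\psi_c$ is given by the Tate pairing, up to sign \cite{Lichtenbaum}.
This pairing is perfect \cite[Theorem III.7.8]{MilneADT}.

If $G$ is affine, then the cup product
$$
 H^1(K,G)\times H^1(K,\mathcal{H}om(G,\GG_m))\,\longrightarrow\,\Br(K)
$$
is a perfect pairing \cite[Theorem 1.2.4]{Rosengarten}.
An element of the second factor defines an extension $E$ of $G$ by $\GG_m$.
Up to sign, its cup product with $c$ is the obstruction to lifting the torsor $C^{\rm sm}$ to an $E$-torsor.
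In other words, $E$ defines a translation-invariant class in $\Pic(G_{K^s})$, hence a Galois-invariant class in $\Pic(C^{\rm sm}_{K^s})$,
and the cup product is the obstruction to representing it by an invertible sheaf on $C^{\rm sm}$.

Now, $C^{\rm sm}$ is the complement of one purely inseparable point of degree $p$.
Thus, its units are constant, and $\Pic^0_C(K^s)=G(K^s)$ embeds into $\Pic(C^{\rm sm}_{K^s})$ with index $p$.
The extensions $E$ whose class comes from a point $Q_E\in G(K)$ therefore form a subgroup of index at most $p$, which does not depend on $c$.
On this subgroup, the cup product with $c$ is $\pm\psi_c(Q_E)$.
The assertion follows.
\end{proof}

\begin{Lemma}\label{lem:conductor}
Let $f:X\to\PP^1$ be of type $(\chi;\bm)$ over $\FF_q$, and let $t_i$ be a rational point.
Let $O=\FF_q[[t]]$ be the completed local ring at $t_i$, let $K$ be its field of fractions, and let $c\in H^1(K,G)$ be the class of $X$.
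Then $\psi_c$ vanishes on the kernel of $\cG(O)\to\cG(O/t^{2d_i+1})$.
\end{Lemma}

\begin{proof}
On formal groups, (\ref{eq:q}) is given by a power series $\varphi\in O[[z]]$ without constant term,
whose linear coefficient has valuation $d_i$.
By Hensel's lemma, $\varphi(t^{d_i+1}O)=t^{2d_i+1}O$.
Thus, every element of the kernel comes from an $O$-valued point of $\Pic^0_{X/\PP^1}$.
Since $\Br(O)=0$, such a point is represented by an invertible sheaf.
\end{proof}

\subsection{Global classes}
Let $J\to\PP^1$ be a Jacobian fibration with $\chi_0\geq1$ over a finite field $\FF_{q_0}$,
and let $t_1,\dots,t_r$ be distinct rational points.
We attach two integers to these data:
\begin{enumerate}
\item[-] $e$ is the dimension of the largest subspace of $H^2(J,\OO_J)$ on which Frobenius is nilpotent,
\item[-] $a$ is the number of points $t_i$ at which the fiber of $\cG$ is additive.
\end{enumerate}
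Frobenius acts on $H^2(J,\OO_J)=H^1(\PP^1,\OO(-\chi_0))$ as the $p$-th power map followed by multiplication with
the Hasse invariant of the Weierstra\ss\ equation.
In particular, $e=\chi_0-1$ and $a=r$ if $J$ is quasi-elliptic.

In the next two statements, $q$ runs through the powers of $q_0$, and $n\geq1$ is fixed.
The implied constants do not depend on $q$.

\begin{Lemma}\label{lem:sha}
The number of classes in $H^1(\FF_q(t),G)[n]$ that are trivial at all places is $O(q^e)$.
\end{Lemma}

\begin{proof}
A torsor that is trivial at all places extends to a $\cG$-torsor over $\PP^1$.
Thus, the quasi-elliptic case follows from Lemma \ref{lem:h1}.

In the elliptic case, the group in question is $\Br(J_{\FF_q})[n]$ by \cite[\S4]{Grothendieck}.
This is a quotient of $H^2_{\rm fl}(J_{\FF_q},\mu_n)$.
Put $\overline{J}:=J_{\Fbar}$.
Since $H^1_{\rm fl}(\overline{J},\mu_n)$ is finite, the Hochschild--Serre spectral sequence shows that it suffices
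to bound the Galois invariants of $H^2_{\rm fl}(\overline{J},\mu_n)$.
The prime-to-$p$ part of this group is finite, so we may assume $n=p^\nu$.

Then it is the group of $\Fbar$-points of a quasi-algebraic group over $\FF_{q_0}$, see \cite{MilneFlat}.
It is an extension of $H^2(\overline{J},W\Omega^1_{\log})[p^\nu]$ by the finite group $H^1(\overline{J},W\Omega^1_{\log})/p^\nu$.
By \cite[Th\'eor\`eme IV.3.3]{IR}, the identity component of $H^2(\overline{J},W\Omega^1_{\log})$ has the same dimension
$T^{0,2}$ as the domino attached to the differential $H^2(W\OO)\to H^2(W\Omega^1)$.
By definition, $T^{0,2}=\dim D/VD$, where $D$ is the part of degree zero of this domino.
Now, $D$ is a quotient of $H^2(W\OO)$ on which $F$ is nilpotent.
Hence $D/VD$ is a quotient of $H^2(\overline{J},\OO)$ on which Frobenius is nilpotent, and $T^{0,2}\leq e$.
A quasi-algebraic group of dimension at most $e$ has $O(q^e)$ points over $\FF_q$.
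\end{proof}

\begin{Proposition}\label{prop:count}
The number of classes in $H^1(\FF_q(t),G)[n]$ that come from a fibration of type $(\chi;\bm)$ with multiple fibers over $t_1,\dots,t_r$ is
$$
 O\big(q^{\,e+a+2(\chi-\chi_0)}\big).
$$
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:sha}, we only have to count the possible collections of local classes.

If $v$ is none of the $t_i$, then the geometric fiber over $v$ has a reduced component, so that the local class is unramified.
By the theorems of Lang and Hensel, it lies in $H^1(k(v),\Phi_v)$.
The product of the orders of these groups is bounded independently of $q$.

By (\ref{eq:d}), there are only finitely many possibilities for $(d_1,\dots,d_r)$, and we fix one.
By Lemma \ref{lem:duality} and Lemma \ref{lem:conductor}, the class at $t_i$ is determined, up to $p$ choices,
by a character of a group of order $O(q^{2d_i+1})$.
If the fiber of $\cG$ at $t_i$ is not additive, we can say more.
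In this case $J$ is elliptic, $d_i=0$, and the character has order dividing $n$.
The group is then an extension of a subgroup of $\Phi_{t_i}$ by the $\FF_q$-points of an elliptic curve or of a one-dimensional torus.
So it has only a bounded number of such characters.
Altogether, we find $O(q^{a+2\sum d_i})$ collections, and (\ref{eq:d}) gives the assertion.
\end{proof}

\subsection{Upper bounds}
For elliptic fibrations, we have to know that a large value of $e$ imposes enough conditions on the Jacobian.
Let $A$ be the space of all Weierstra\ss\ coefficients $(a_1,\dots,a_6)$ with $\chi_0=\chi$.
The Hasse invariant is a weighted homogeneous polynomial in the $a_j$.
Thus, every point of $A$, however degenerate, defines a $p$-linear endomorphism of $H^1(\PP^1,\OO(-\chi))$.
Let $A_e\subseteq A$ be the closed subset where its nilpotent part has dimension at least $e$.

\begin{Lemma}\label{lem:codim}
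For $0\leq e\leq\chi-1$, every component of $A_e$ has codimension at least $e$ in $A$.
\end{Lemma}

\begin{proof}
Every component is stable under rescaling, and so it contains the origin.
Let $A'\subset A$ be the linear subspace of equations $y^2+a_1xy=x^3$.
By the dimension theorem for intersections in affine space, it suffices to show that $A_e\cap A'$ has codimension at least $e$ in $A'$.

On $A'$, the Hasse invariant is $a_1^{p-1}$.
Let $a_1\neq0$, and let $D$ be its divisor of zeros, which has degree $\chi$.
Then our endomorphism is the Frobenius on
$$
 H^1(\PP^1,\OO(-D))\,\cong\,H^0(\OO_D)/k .
$$
Its nilpotent part has dimension $\chi-\deg D_{\rm red}$.
The forms with at most $\chi-e$ distinct zeros have codimension $e$.
\end{proof}

\begin{Theorem}\label{thm:upper}
In $\MM\otimes\Fbar$, the elliptic locus has dimension at most $\delta$.
The quasi-elliptic locus has dimension at most $\gamma_p$, where
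$$
 \gamma_2:=7\chi-2+2r\qquad\mbox{and}\qquad\gamma_3:=5\chi-2+2r .
$$
\end{Theorem}

\begin{proof}
Consider an irreducible component of one of the two loci.
Since automorphism groups are finite, slicing a smooth chart gives a variety $S$ of the same dimension
with a quasi-finite morphism to this component.
In particular, every isomorphism class occurs only a bounded number of times in the family over $S$.
The numbers $\lambda^2$ and $n:=\deg\lambda|_{X_\eta}$ are constant on $S$.

Choose a minimal Weierstra\ss\ equation for the Jacobian over the geometric generic point of $S$,
and let $A$ and $H$ be as in the corresponding row of the table in Section \ref{sec:gen}.
We replace $S$ by a variety that is quasi-finite and dominant over it.
Then we may assume that this equation, together with its identification with the Jacobian, spreads out to a morphism $w:S\to A$.
We may also assume that every $w(s)$ is minimal, and that $e$ and $a$ are constant on $S$.
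Let $B$ be the image of
$$
 H\times S\,\longrightarrow\,A\times(\PP^1)^r,\qquad (h,s)\,\mapsto\,\big(h\cdot w(s),\,t_1(s),\dots,t_r(s)\big),
$$
and let $T$ be the fiber over a closed point of $B$.
It is quasi-finite over $S$, because stabilizers in $H$ are finite.

The variety $T$ parametrizes polarized fibrations with fixed points $t_i$,
together with an identification of their Jacobians with a fixed $J$.
All these data are defined over some $\FF_{q_0}$.
Every point of $T(\FF_q)$ gives a class in $H^1(\FF_q(t),G)$, which is killed by $n$, since $\Pic^n_{X_\eta}$ has a rational point.
The class determines the fibration.
By Lemma \ref{lem:pol}, each class thus arises from a bounded number of points.
From Proposition \ref{prop:count} and the Lang--Weil estimate, we get $\dim T\leq e+a+2(\chi-\chi_0)$, and so
\begin{equation}\label{eq:dim}
 \dim S\;\leq\;\dim B-\dim H+e+a+2(\chi-\chi_0).
\end{equation}

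In the elliptic case, we have $\chi_0=\chi$.
An elliptic fibration has only finitely many additive fibers, so Lemma \ref{lem:codim} gives
$$
 \dim B\;\leq\;(\dim A-e)+(r-a).
$$
Hence $\dim S\leq\dim A-\dim H+r=\delta$.

In the quasi-elliptic case, we have $e=\chi_0-1$, $a=r$ and $\dim B\leq\dim A+r$.
The right hand side of (\ref{eq:dim}) is then at most $\gamma_2-5(\chi-\chi_0)$ if $p=2$,
and at most $\gamma_3-3(\chi-\chi_0)$ if $p=3$.
Since $\chi_0\leq\chi$, the assertion follows.
\end{proof}

\section{Quasi-Elliptic Fibrations with Many Moduli}
\label{sec:qe}

In this section, $k$ is algebraically closed of characteristic $p\in\{2,3\}$.

\subsection{A local model}
Consider a quasi-elliptic Weierstra\ss\ equation near a point of $\PP^1$ over which its total space is regular.
After a substitution, we may assume that the cusp of this fiber is at $x=y=0$.
Then $a_6$ is a local parameter, which we call $t$.
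If $p=2$, we also have $a_4=tb$ for some $b\in O:=k[[t]]$.
By (\ref{eq:add}), every $h\in\cW\otimes k((t))$ defines a $G$-torsor $\{P=h\}$ over $k((t))$.
By Hensel's lemma, its class only depends on the polar part of $h$.

\begin{Lemma}\label{lem:local}
Let $\alpha\in k^\times$. Put $h=\alpha/t$ if $p=3$, and $h=(\alpha/t,0)$ if $p=2$.
Let $X$ be the minimal regular model over $O$ of the torsor $\{P=h\}$.
Then the special fiber of $X$ is irreducible of multiplicity $p$, and $H^1(X,\OO_X)$ is torsion-free.
\end{Lemma}

\begin{proof}
Let $O':=O[s,\epsilon^{\pm1}]/(\epsilon s^p-t)$, which is a regular ring.
We substitute
$$
 u=\frac{U}{s^2Z},\qquad v=\frac{V}{sZ},\qquad w=\frac{W}{sZ}
$$
into $P=h$.
For $p=3$, we obtain the family of plane cubics
$$
 Y\,:\quad V^3+\epsilon U^3-sUZ^2\,=\,\alpha\epsilon^{-1}Z^3
$$
over $O'$. For $p=2$, we obtain the family of space quartics
$$
 Y\,:\quad V^2+UZ+\epsilon bU^2\,=\,\alpha\epsilon^{-1}Z^2,\qquad W^2+\epsilon U^2+sVZ\,=\,0 .
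$$

First, we check that $Y$ is regular along $s=0$.
If $p=3$, the derivatives with respect to $s$ and $\epsilon$ are $-UZ^2$ and $U^3+\alpha\epsilon^{-2}Z^3$.
They vanish simultaneously only if $U=Z=0$, and then also $V=0$.
If $p=2$, the differentials of the two equations along $s=0$ have the form
$$
 Z\,dU+U\,dZ+(\cdots)\,d\epsilon\qquad\mbox{and}\qquad U^2d\epsilon+VZ\,ds .
$$
If they are dependent, then $U=VZ=0$, and the equations force $V=Z=W=0$.

Next, let $\GG_m$ act on $s,\epsilon,U,V,W,Z$ with weights $1,-p,2,1,1,0$.
This action preserves $Y$, as well as $t,u,v,w$.
All stabilizers are contained in $\mu_p$, and the fixed points of $\mu_p$ lie over $s=0$.
For $p=3$ they are the three coordinate points, and for $p=2$ they form the lines $V=W=0$ and $U=Z=0$.
None of them lies on $Y$.
Thus, the action is free, and
$$
 X\,:=\,Y/\GG_m\,=\,Y_1/\mu_p,\qquad\mbox{where }Y_1:=Y\cap\{\epsilon=1\},
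$$
is a proper and flat model of our torsor.
It is regular along its special fiber, hence everywhere.

The special fiber of $Y_1\to{\rm Spec}\,k[[s]]$ is a triple line or a double smooth conic.
So the special fiber of $X$ is irreducible, and $X$ is minimal.
Its multiplicity is divisible by $p$, since $t=\epsilon s^p$, and thus equal to $p$.
Finally, $H^1(X,\OO_X)$ is the $\mu_p$-invariant part of $H^1(Y_1,\OO_{Y_1})$.
The latter is free over $k[[s]]$, because $Y_1$ is a family of complete intersections.
\end{proof}

\subsection{The global construction}

\begin{Theorem}\label{thm:family}
Let $\chi\geq1$, let $r\geq0$, and let $\bm=(p,\dots,p)$.
If $k$ has sufficiently large transcendence degree over $\FF_p$,
then there is a quasi-elliptic fibration of type $(\chi;\bm)$ over $k$
that cannot be defined over an algebraically closed field of transcendence degree less than $\gamma_p$.
In particular, the quasi-elliptic locus of $\MM\otimes\FF_p$ has dimension $\gamma_p$.
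\end{Theorem}

\begin{proof}
We take $A$ and $H$ from the table, with $\chi_0=\chi$.
Choose $w\in A(k)$ and $t_1,\dots,t_r\in k$ with algebraically independent coordinates,
and let $k_1\subset k$ be the algebraic closure of the field that they generate.
Then $w$ is the minimal equation of a Jacobian fibration $J$, and its total space is regular over the $t_i$.

At each $t_i$, the polar parts in Lemma \ref{lem:local} span a line in $\cW(t_i)/\cW$.
These lines define a sheaf $\cW\subseteq\cW'\subseteq\cW(\sum t_i)$ over $k_1$, such that $\cW'/\cW$ has length $r$.
Consider the first hypercohomology of the complex $P:\cV\to\cW'$, placed in degrees $0$ and $1$.
Since $H^0(\cW)=0$, it is the group of points of the algebraic group
$$
 N\,:=\,H^1(\cV)\times_{H^1(\cW)}H^0(\cW'/\cW)
$$
over $k_1$.
By Lemma \ref{lem:h1}, $N$ has dimension $\chi-1+r$, and there is an exact sequence
$$
 0\,\to\,H^1(\PP^1_k,\cG)\,\to\,N(k)\,\to\,k^r\,\to\,0 .
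$$
Restriction to the generic point gives a homomorphism $N(k)\to H^1(k(t),G)$.
If $\xi\in N(k)$ maps to $(\alpha_1,\dots,\alpha_r)\in k^r$, then its class is locally trivial away from the $t_i$.
At $t_i$, it is the class of Lemma \ref{lem:local} with parameter $\alpha_i$, which is non-trivial if $\alpha_i\neq0$.
Hence the kernel of this homomorphism equals the kernel of $H^1(\PP^1_k,\cG)\to H^1(k(t),G)$.
This is a quotient of $\bigoplus_v\Phi_v$, and thus finite.

Now let $\xi\in N(k)$ be a generic point over $k_1$ of the identity component of $N$, and let $f:X\to\PP^1$ be the fibration that it defines.
All $\alpha_i$ are non-zero.
Away from the $t_i$, the fibration is \'etale locally isomorphic to $J$.
By Lemma \ref{lem:local}, it has exactly $r$ multiple fibers, and $R^1f_*\OO_X$ is torsion-free.
The Euler number of a quasi-elliptic fibration over $\PP^1$ is $4+\sum_v(n_v-1)$,
where $n_v$ is the number of components of the fiber over $v$.
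These numbers are the same for $X$ and $J$.
Thus, $\chi(\OO_X)=\chi$, and $f$ is of type $(\chi;\bm)$.

Suppose that $f$ is defined over an algebraically closed subfield $k_0\subseteq k$.
Then $t_i\in k_0$, and there is some $h\in H(k)$ with $h\cdot w\in A(k_0)$.
Let $k_2$ be the algebraic closure of $k_0(h)$, which contains $k_1$.
The Jacobian of $f$ has only finitely many identifications with $G$, so they are all defined over $k_2$.
Therefore, the class of $\xi$ in $H^1(k(t),G)$ is fixed by $\Aut(k/k_2)$.
It follows that $\xi$ has a finite orbit under this group, that is, $\xi\in N(k_2)$.
We conclude that
$$
 {\rm trdeg}\,k_0\;\geq\;{\rm trdeg}\,k_2-\dim H\;\geq\;\dim A+r+(\chi-1+r)-\dim H\;=\;\gamma_p .
$$

A geometric point of a substack of $\MM\otimes\FF_p$ of dimension $d$ can be defined over an algebraically closed field
of transcendence degree at most $d$, since automorphism groups are finite.
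Choosing any polarization on $X$, we see that the bound of Theorem \ref{thm:upper} is attained.
\end{proof}

\begin{Remark}
After subtracting $3=\dim\Aut(\PP^1)$, we recover some known numbers.
For $\chi=2$ and $r=0$, we get $9$ moduli if $p=2$, and $5$ moduli if $p=3$.
These are the dimensions of the families of supersingular K3 surfaces of Artin invariant at most $10$ and at most $6$.
For $\chi=1$ and $p=r=2$, we get $6$ moduli of quasi-elliptic classical Enriques surfaces,
in agreement with the normal form of Katsura and Sch\"utt \cite{KS}.
\end{Remark}

\section{Flatness and Lifting}
\label{sec:lift}

We note that $\gamma_2-\delta=r-(3\chi+3)$ and that $\gamma_3-\delta=r-(5\chi+3)$.

\begin{Definition}
The type $(\chi;\bm)$ is \emph{excessive at $p$} if $p\in\{2,3\}$, if all $m_i$ are equal to $p$, and if $\gamma_p>\delta$.
\end{Definition}

\begin{Theorem}\label{thm:flat}
Let $x$ be a geometric point of $\MM(\chi;\bm)$ in characteristic $p>0$.
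Assume that $x$ is elliptic, or that $(\chi;\bm)$ is not excessive at $p$.
Then $\MM(\chi;\bm)$ is a flat local complete intersection over $\ZZ$ of relative dimension $\delta$ at $x$.
The surface lifts over a finite extension of the Witt ring, together with its fibration, its multiple fibers and its polarization.

If $(\chi;\bm)$ is excessive at $p$, then $\MM(\chi;\bm)$ has an irreducible component of dimension $\gamma_p$ that lies in characteristic $p$.
\end{Theorem}

\begin{proof}
In the first case, the fiber of $\MM$ has dimension at most $\delta$ at $x$ by Theorem \ref{thm:upper},
and Proposition \ref{prop:lower} applies.
Every point of $\MM\otimes\QQ$ specializes to a point of some characteristic $\ell\geq5$, which is necessarily elliptic.
Thus, $\MM\otimes\QQ$ is a local complete intersection of dimension $\delta$, and all fibers of its closure have dimension at most $\delta$.
The last assertion now follows from Theorem \ref{thm:family}.
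\end{proof}

Together with Proposition \ref{prop:stack} and Theorem \ref{thm:family}, this proves the third theorem of the introduction.
We turn to the first one and its corollary.

\begin{Theorem}\label{thm:lift}
Let $X$ be a smooth projective surface with $H^1(\OO_X)=0$ over an algebraically closed field $k$ of characteristic $p>0$,
which is not of general type.
Unless the minimal model of $X$ is quasi-elliptic of a type that is excessive at $p$,
the surface $X$ lifts over a finite extension of $W(k)$.
In particular, $X$ lifts if the torsion subgroup of $\Pic(X)$ has order less than $64$.
\end{Theorem}

\begin{proof}
A blow-up of a liftable surface lifts, since closed points extend to sections.
So we may assume that $X$ is minimal.
Minimal rational surfaces lift, and K3 surfaces lift by \cite{Deligne}.
Otherwise, $X$ is a classical Enriques surface or has Kodaira dimension one.
In both cases it has a genus-one fibration, whose base is $\PP^1$ since $H^1(\OO_X)=0$.
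We choose a polarization and apply Theorem \ref{thm:flat}.

If a fibration has $r\geq1$ fibers of multiplicity $p$, then the classes $F_i-F_1$ generate a subgroup $(\ZZ/p\ZZ)^{r-1}$ of $\Pic(X)$.
Excessive types have $r\geq7$, which gives the last assertion.
\end{proof}

In the excessive case, Theorem \ref{thm:flat} yields points that do not lift inside $\MM(\chi;\bm)$.
The underlying surfaces might still lift with another polarization, or to surfaces with other multiplicities.
We now exclude this.

\begin{Lemma}\label{lem:liftable}
Let $(\chi;\bm)$ be excessive at $p$.
There is a closed substack of $\MM(\chi;\bm)\otimes\FF_p$ of dimension at most $\delta$
that contains every geometric point whose underlying polarized surface $(X,\lambda)$ lifts.
\end{Lemma}

\begin{proof}
Let $\PM$ be the stack over $\ZZ$ of polarized smooth surfaces with $H^1(\OO_X)=0$.
By (\ref{eq:can}), surfaces of excessive type have Kodaira dimension one.
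On a minimal surface of Kodaira dimension one, the genus-one fibration is unique up to $\Aut(\PP^1)$.
For every type of Kodaira dimension one, the non-empty fibers of the forgetful morphism from the moduli stack to $\PM$ therefore have dimension $3$.

Suppose that $(X,\lambda)$ lifts.
Then it lies on an irreducible component $\PM'$ of $\PM$ that dominates ${\rm Spec}\,\ZZ$.
Let $(X',\lambda')$ be its geometric generic point.
By specialization, $K_{X'}$ is nef, and we have $K_{X'}^2=0$, $K_{X'}\cdot\lambda'>0$ and $\chi(\OO_{X'})=\chi$.
Hence $X'$ is minimal of Kodaira dimension one, and of some type $(\chi;\bm')$ with $r'$ multiple fibers.
From (\ref{eq:can}) and semi-continuity, we obtain
$$
 2\chi-3+r'\;\leq\;h^0(\omega_{X'}^{\otimes2})\;\leq\;h^0(\omega_X^{\otimes2})\;=\;2\chi-3+r ,
$$
that is, $r'\leq r$.
We saw in the proof of Theorem \ref{thm:flat} that $\MM(\chi;\bm')\otimes\QQ$ has dimension $10\chi+1+r'\leq\delta$.
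Thus, $\PM'\otimes\QQ$ has dimension at most $\delta-3$, and so does $\PM'\otimes\FF_p$.
The inverse image in $\MM(\chi;\bm)\otimes\FF_p$ of the locally finite union of all these components $\PM'$ has the required properties.
\end{proof}

\begin{Theorem}\label{thm:nonlift}
Let $(\chi;\bm)$ be excessive at $p$.
\begin{enumerate}
\item Over every algebraically closed field of sufficiently large transcendence degree over $\FF_p$,
 there is a quasi-elliptic surface of type $(\chi;\bm)$ that does not lift.
\item If $\chi=1$, then there is such a surface over $\Fbar$, and $p$ is nilpotent in the hull of its deformation functor.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $f:X\to\PP^1$ be as in Theorem \ref{thm:family}.
If $X$ lifted, then it would lift with some polarization $\lambda$.
By Lemma \ref{lem:liftable}, $f$ could then be defined over an algebraically closed field of transcendence degree at most $\delta<\gamma_p$.
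This contradiction proves (1).

Now let $\chi=1$.
Since $\gamma_p>\delta$, the quasi-elliptic locus has an $\Fbar$-valued point $(X,f,\lambda)$ outside the substack of Lemma \ref{lem:liftable}.
Since $H^2(\OO_X)=0$, the class $\lambda$ extends to every formal deformation of $X$.
If $p$ were not nilpotent in the hull, then $X$ would have a formal lifting over a finite extension of $W(\Fbar)$.
This would be polarized by $\lambda$, hence algebraizable, contrary to our choice of the point.
Thus, $p$ is nilpotent in the hull, and in particular, $X$ does not lift.
\end{proof}

\begin{Remark}
In the boundary cases $r=3\chi+3$ and $r=5\chi+3$, the quasi-elliptic locus has dimension exactly $\delta$.
It then contains a whole component of $\MM\otimes\FF_p$.
A general fibration on this component has no elliptic deformation in $\MM\otimes\FF_p$.
Nevertheless, it lifts to an elliptic fibration in characteristic zero by Theorem \ref{thm:flat}.
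It would be interesting to know how much ramification these liftings require.
\end{Remark}

\end{document}
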